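\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\by}{{\bf y}}
\newcommand{\bw}{{\bf w}}
\newcommand{\be}{{\bf e}}
\newcommand{\bfm}{{\bf m}}
\newcommand{\bxi}{\bm{\xi}}
\newcommand{\bet}{\bm{\eta}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{Sharp Sobolev inequalities on quantum Euclidean spaces}
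\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum Euclidean spaces carry a trace and a gradient, and therefore a Sobolev inequality. We prove that its best constant is the Aubin--Talenti constant, in every dimension $d\ge3$ and for every deformation, and that this constant is never attained when the space is noncommutative. The proof rests on a general principle: for any symmetric Markov semigroup, commutative or not, the Euclidean logarithmic Sobolev inequality implies the Euclidean Sobolev inequality with no loss in the constant. We also obtain sharp Gagliardo--Nirenberg inequalities and a Sobolev inequality for noncommuting covariant derivatives. In the commutative case, the method gives the sharp $L_2$-Sobolev inequality on minimal submanifolds of any codimension and bounds the Yamabe constant from below by Perelman's entropy.
\end{abstract}
\maketitle

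\section{Introduction}

The sharp Sobolev inequality of Aubin \cite{Au} and Talenti \cite{Ta} is one of the basic quantitative facts about Euclidean space. It says that for $d\ge 3$,
\begin{equation}\label{AT}
S_d\|f\|_{\frac{2d}{d-2}}^2\le\|\nabla f\|_2^2,\qquad S_d=\pi d(d-2)\Big(\frac{\Gamma(d/2)}{\Gamma(d)}\Big)^{\frac2d}.
\end{equation}
The constant carries geometric information. It is the threshold in the Yamabe problem, and a complete $d$-manifold of nonnegative Ricci curvature on which \eqref{AT} holds is isometric to $\R^d$ \cite{Le}.

In noncommutative geometry the role of $\R^d$ is played by the quantum Euclidean space $\R_\theta$. Here $\theta$ is a real skew-symmetric $d\times d$ matrix, and the coordinates satisfy $[x_j,x_k]=-i\theta_{jk}$. The von Neumann algebra $\R_\theta$ has a trace $\tau_\theta$ and partial derivatives $D_1,\dots,D_d$, and we write $\|\nabla a\|_2^2=\sum_j\|D_ja\|_2^2$. Singular integrals on $\R_\theta$ were developed in \cite{GJP}. Gao, Junge and McDonald \cite{GJM} introduced covariant derivatives of constant curvature on $\R_\theta$ and showed that the local index formula keeps its commutative form. Sobolev embeddings enter the construction of their spectral triple, and they underlie the study of nonlinear equations on $\R_\theta$ \cite{Mc}. Lafleche \cite{La} proved the critical Sobolev inequalities on quantum phase space, with explicit estimates for the best constants. Recently Qiu and Xiong \cite{QX} found the best constant in the Hausdorff--Young inequality on $\R_\theta$.

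In this paper we determine the Sobolev constant of $\R_\theta$. The known proofs of \eqref{AT} use rearrangement \cite{Au,Ta}, conformal symmetry \cite{Li}, the Brunn--Minkowski inequality \cite{BL}, mass transport \cite{CNV} or nonlinear diffusion, and none of these carries over directly. Nor does \eqref{AT} follow from the Hausdorff--Young and H\"older inequalities. For $d=3,4,6$ the exponent is an integer, and one can compare a positive operator with the function whose Fourier transform is the modulus of its own. This argument says nothing in the other dimensions. Our main result covers all of them.

\begin{theorem}[cf. Theorem \ref{main}]\label{A}
Let $d\ge3$ and let $\theta$ be arbitrary. Then
\[S_d\|a\|_{\frac{2d}{d-2}}^2\le\|\nabla a\|_2^2\qquad\text{for all } a\in L_{\frac{2d}{d-2}}(\R_\theta).\]
The constant $S_d$ is optimal. If $\theta\ne0$, the inequality is strict for every $a\neq0$.
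\end{theorem}

We prove the same statement, for all $d\ge2$, for the Gagliardo--Nirenberg inequalities of Del Pino and Dolbeault \cite{DD} that lead from the Sobolev to the logarithmic Sobolev inequality. For the standard symplectic $\theta$ in dimension $d=2m\ge4$, Theorem \ref{A} is a sharp uncertainty relation for the Wigner--Yanase information: every density operator $\rho$ on $L_2(\R^m)$ satisfies, in Schatten norms,
\[\sum_{j=1}^m\big(\|[P_j,\sqrt\rho]\|_2^2+\|[Q_j,\sqrt\rho]\|_2^2\big)>\frac{S_{2m}}{2\pi}\,\|\rho\|_{\frac m{m-1}},\]
where $P_j$ and $Q_j$ are the momentum and position operators.

Theorem \ref{A} comes from a principle that does not refer to $\R_\theta$. For a semifinite von Neumann algebra $(\M,\tau)$, put $\Ent(g)=\tau(|g|^2\log|g|^2)-\|g\|_2^2\log\|g\|_2^2$.

\begin{theorem}[cf. Theorem \ref{markov}]\label{B}
Let $\cE$ be the Dirichlet form of a symmetric Markov semigroup on $(\M,\tau)$, and let $d>2$. Suppose that the Euclidean logarithmic Sobolev inequality
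\begin{equation}\label{LSI}
\frac{\pi e d}{2}\,\|g\|_2^2\exp\Big(\frac{2\Ent(g)}{d\,\|g\|_2^2}\Big)\le\cE(g)
\end{equation}
holds for all nonzero positive $g\in\dom\cE\cap L_1\cap L_\infty$. Then $S_d\|a\|^2_{2d/(d-2)}\le\cE(a)$ for all positive $a\in\dom\cE$.
\end{theorem}

No locality or curvature is assumed. The implication with some constant is classical; see \cite{BCLS}. With sharp constants, Beckner and Pearson \cite{BP} went in the opposite direction by letting $d\to\infty$, and Carlen, Carrillo and Loss \cite{CCL} derived the dual form of \eqref{AT} from one Gagliardo--Nirenberg inequality. To our knowledge Theorem \ref{B} is new even when $\M$ is commutative. The idea is that the Aubin--Talenti extremal is a superposition of Gaussians. We apply \eqref{LSI} to all the operators $\exp(-\frac t2a^{-2/(d-2)})$, $t>0$, and integrate in $t$. What remains is an inequality on the half-line, which we prove by a monotone change of variable. Thus transport takes place only in the parameter $t$, and the underlying space need not have points.

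We next turn to the setting of \cite{GJM}, where the $D_j$ are replaced by covariant derivatives $\xi_j$ with
\[[\xi_j,x_k]=-i\delta_{jk},\qquad[\xi_j,\xi_k]=-i\theta'_{jk},\qquad\Theta=\begin{bmatrix}\theta&-I\\ I&\theta'\end{bmatrix}.\]

\begin{theorem}[cf. Theorem \ref{curved}]\label{C}
For $d\ge3$ and $\psi$ in the Schwartz class of $\R_\theta$,
\[\frac{1+(\det\Theta)^{1/d}}{2}\,S_d\,\|\psi\|_{\frac{2d}{d-2}}^2\le\sum_j\|\xi_j\psi\|_2^2 .\]
\end{theorem}

The determinant $\det\Theta$ also governs the index pairing computed in \cite{GJM} for $d=2$. When $\theta=0$, the diamagnetic inequality shows that curvature cannot lower the Sobolev constant. We show by an example that on $\R_\theta$ it can.

Finally, the method has consequences for ordinary manifolds. Applied to an entropy inequality with potential $R/4$, it produces exactly the conformal Laplacian.

\begin{theorem}[cf. Corollaries \ref{sub} and \ref{yamabe}]\label{D}
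Let $d\ge3$.
\begin{enumerate}
\item[i)] Inequality \eqref{AT} holds for compactly supported functions on every $d$-dimensional minimal submanifold of a Euclidean space, whatever the codimension.
\item[ii)] For every closed Riemannian $d$-manifold, the Yamabe constant and Perelman's entropy satisfy $Y(M,[g])\ge e^{2\nu(g)/d}\,Y(\mathbb S^d)$.
\end{enumerate}
\end{theorem}

In codimension at most two, part i) also follows from Brendle's isoperimetric inequality \cite{Br1}.

The paper is organized as follows. Section 2 collects the facts about $\R_\theta$ that we need. Section 3 proves \eqref{LSI} on $\R_\theta$. Section 4 passes from entropy to Sobolev inequalities and contains the proofs of Theorems \ref{B} and \ref{D}. Theorems \ref{A} and \ref{C} are proved in Section 5.

\section{Preliminaries on quantum Euclidean spaces}

In this section we fix notation and prove two lemmas. We refer to \cite[Section 2]{GJM} and \cite{GJP} for the construction of $\R_\theta$, and to \cite{FK} for measurable operators and noncommutative $L_p$-spaces.

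\subsection{Definitions and notation}
Boldface letters denote vectors in $\R^d$. The algebra $\R_\theta$ is generated by unitaries $\la_\theta(\bxi)=e^{i\bxi\cdot x}$ with
$\la_\theta(\bxi)\la_\theta(\bet)=e^{\frac i2\bxi\cdot\theta\bet}\la_\theta(\bxi+\bet)$. For a Schwartz function $f$ one sets
\[\la_\theta(f)=(2\pi)^{-d}\int\hat f(\bxi)\la_\theta(\bxi)\,d\bxi,\qquad\tau_\theta(\la_\theta(f))=\int f .\]
These operators form the Schwartz class $\cS_\theta$, and $\tau_\theta$ extends to a normal faithful semifinite trace. We have
\begin{equation}\label{planch}
\|\la_\theta(f)\|_2=\|f\|_2,\qquad\|\la_\theta(f)\|_\infty\le(2\pi)^{-d}\|\hat f\|_1 ,
\end{equation}
and $\la_\theta$ extends to a unitary from $L_2(\R^d)$ onto $L_2(\R_\theta)$. For $a=\la_\theta(f)$ we write $\hat a=\hat f$. If also $a\in L_1$, then $\hat a(\bxi)=\tau_\theta(a\la_\theta(\bxi)^*)$ is continuous.

The translations $\al_\by(\la_\theta(\bxi))=e^{i\bxi\cdot\by}\la_\theta(\bxi)$ are trace preserving automorphisms. The commutation relation gives
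\begin{equation}\label{inner}
\la_\theta(\bet)\,a\,\la_\theta(\bet)^*=\al_{-\theta\bet}(a),\qquad
\la_\theta(e^{i\bfm\cdot}f)=\la_\theta(\bfm)\,\al_{\theta\bfm/2}(\la_\theta(f)).
\end{equation}
For an invertible matrix $C$, the map
\begin{equation}\label{change}
\la_\theta(f)\longmapsto\la_{\tilde\theta}(f\circ C),\qquad\tilde\theta=C^{-1}\theta (C^{-1})^t,
\end{equation}
extends to an isomorphism $\R_\theta\to\R_{\tilde\theta}$. It multiplies the trace by $|\det C|^{-1}$ and carries $\al_{C\by}$ to $\al_\by$.

The derivative $D_j$ multiplies $\hat a$ by $\bxi_j$. More generally $\chi(D)$ multiplies $\hat a$ by $\chi$. For $\chi\in C_c^\infty(\R^d)$ it is an average of translations against an integrable kernel, so it acts on every $L_p(\R_\theta)$. For $a\in L_p(\R_\theta)$ with $1\le p<\infty$, and $\be\in\R^d$, let $D_\be a=\sum_j\be_jD_ja$ in the sense of distributions, and put $\|D_\be a\|_2=\infty$ if this is not in $L_2$. Then
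\begin{equation}\label{quot}
\|D_\be a\|_2=\lim_{h\to0}|h|^{-1}\|\al_{h\be}(a)-a\|_2 .
\end{equation}
Indeed, if the difference quotients are bounded along a sequence, a weak limit point is $iD_\be a$. In that case $\al_{h\be}(a)-a=i\int_0^h\al_{s\be}(D_\be a)\,ds$, so the quotients converge in $L_2$. The quantity $\|\nabla a\|_2^2=\sum_j\|D_{\be_j}a\|_2^2$ is the same for all orthonormal bases $(\be_j)$.

\subsection{Functions of two operators}
The following device of Connes \cite{Co} will replace the chain rule.

\begin{lemma}\label{joint}
Let $a,b\in L_p(\M,\tau)$ be self-adjoint, $p<\infty$. There is a positive measure $\nu$ on $\R^2\setminus\{0\}$ such that $\nu(E\times F)=\tau(1_E(a)1_F(b))$ whenever $E$ or $F$ is bounded away from $0$. For continuous $\phi$ with $\phi(0)=0$,
\[\|\phi(a)-\phi(b)\|_2^2=\int|\phi(r)-\phi(s)|^2\,d\nu(r,s),\]
where both sides may be infinite.
\end{lemma}

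\begin{proof}
Left multiplication by $a$ and right multiplication by $b$ are commuting self-adjoint operators on $L_2(\M)$. On a rectangle $E\times F$ as above, let $\nu$ be their joint spectral measure at the vector $1_E(a)1_F(b)\in L_2(\M)$. These measures agree on overlaps.

Put $z=\phi(a)-\phi(b)$, $e=1_{[-\epsilon,\epsilon]}(a)$ and $f=1_{[-\epsilon,\epsilon]}(b)$. Write $z-ezf=(1-e)z+ez(1-f)$. The spectral theorem, applied to the vectors $1-e$ and $e(1-f)$, gives
\[\|z-ezf\|_2^2=\int_{\max(|r|,|s|)>\epsilon}|\phi(r)-\phi(s)|^2\,d\nu .\]
We have $\|z-ezf\|_2\le\|z\|_2$, and $\|ezf\|_\infty\to0$ as $\epsilon\to0$. By Fatou's lemma \cite{FK}, the left side tends to $\|z\|_2^2$.
\end{proof}

Take $\phi(r)=|r|$ and the self-adjoint matrices $\left[\begin{smallmatrix}0&a\\ a^*&0\end{smallmatrix}\right]$ and $\left[\begin{smallmatrix}0&b\\ b^*&0\end{smallmatrix}\right]$. This gives the inequality of Araki and Yamagami \cite{AY}: for arbitrary $a,b\in L_p(\M)$,
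\begin{equation}\label{AYi}
\big\||a|-|b|\big\|_2^2+\big\||a^*|-|b^*|\big\|_2^2\le2\|a-b\|_2^2 .
\end{equation}

\subsection{The commutative limit}

\begin{lemma}\label{limit}
If $\theta_k\to0$ and $\hat f_k\to\hat f$ in $L_1\cap L_2$, then $\|\la_{\theta_k}(f_k)\|_q\to\|f\|_q$ for $2\le q<\infty$.
\end{lemma}

\begin{proof}
By \eqref{planch}, $\|\la_\theta(f)\|_q\le\|\hat f\|_1+\|\hat f\|_2$ for all $\theta$. So we may assume that $f_k=f$ and that $\hat f$ is continuous with compact support. Put $a_k=\la_{\theta_k}(f)$. For $l\ge1$, the moment $\tau_{\theta_k}((a_k^*a_k)^l)$ is the absolutely convergent Fourier integral that expresses $\int|f|^{2l}$, with an additional phase factor tending to $1$. Hence the finite measures $E\mapsto\tau_{\theta_k}(a_k^*a_k1_E(a_k^*a_k))$ have convergent moments. They are supported in a fixed interval, so they converge weakly. Now integrate $s^{q/2-1}$.
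\end{proof}

\section{The logarithmic Sobolev inequality}

In this section we prove \eqref{LSI} on $\R_\theta$, writing $\tau=\tau_\theta$.

\begin{theorem}\label{lsi}
Every nonzero $a\in L_1(\R_\theta)\cap\R_\theta$ satisfies
\[\Ent(a)\le\frac d2\,\|a\|_2^2\log\frac{2\|\nabla a\|_2^2}{\pi ed\,\|a\|_2^2}.\]
\end{theorem}

For $\theta=0$ this is the classical inequality of Stam \cite{St}. For general $\theta$ it can be obtained by differentiating the Hausdorff--Young inequality of \cite{QX} at $p=2$, and we do not claim it as new. We include a direct proof. It localizes $\hat a$ by Gaussian windows, and it is modelled on Janson's flow for complex hypercontractivity \cite{Ja} and on Eldan's stochastic localization \cite{El}. The proof in \cite{QX} also uses a flow.

\subsection{The second variation of entropy}
For $\delta\ge0$ and $b\in L_1\cap L_\infty$, put
\[h_\delta(s)=(s+\delta)\log(s+\delta)-\delta\log\delta,\qquad H_\delta(b)=\tau(h_\delta(b^*b)).\]
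Thus $\Ent(b)=H_0(b)-K(b)$, where $K(b)=\|b\|_2^2\log\|b\|_2^2$. Since $\partial_\delta h_\delta(s^2)=\log(1+s^2/\delta)\le s/\sqrt\delta$ for $s\ge 0$, we have
\begin{equation}\label{reg}
0\le H_\delta(b)-H_0(b)\le2\sqrt\delta\,\|b\|_1 .
\end{equation}
For $\delta>0$ the functional $H_\delta$ is smooth on $L_1\cap L_\infty$, by holomorphic functional calculus. Its first two derivatives grow at most polynomially. Let $\partial_z$ be the Wirtinger derivative at $z=0$ and let $R_r=(r+b^*b)^{-1}$. The resolvent formula for the logarithm gives
\[\partial_zH_\delta(b+zc)=\tau\big((1+\log(\delta+b^*b))b^*c\big),\]
\[\partial_z^2H_\delta(b+zc)=Q_\delta(b;c):=\int_\delta^\infty\tau\big((R_rb^*c)^2\big)\,dr .\]
For $b\ne0$ we also have $\partial_z^2K(b+zc)=\tau(b^*c)^2/\|b\|_2^2$.

\begin{lemma}\label{hess}
We have $|Q_\delta(b;c)|\le\|c\|_2^2$ for all $\delta\ge0$, and $Q_\delta(b;c)\to Q_0(b;c)$ as $\delta\to0$. If $b\neq0$ and $m=\tau(b^*c)/\|b\|_2^2$, then
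\[\Big|Q_0(b;c)-\frac{\tau(b^*c)^2}{\|b\|_2^2}\Big|\le\|c-mb\|_2^2 .\]
\end{lemma}

\begin{proof}
We have $|\tau((R_rb^*c)^2)|\le\|R_rb^*c\|_2^2=\tau(c^*bR_r^2b^*c)$, and $\int_0^\infty bR_r^2b^*\,dr$ is the range projection of $b$. This proves the first two claims. Similarly $\int_0^\infty R_rb^*bR_r\,dr$ is the support projection of $b^*b$. Therefore
\[Q_0(b;c-mb)=Q_0(b;c)-2m\tau(b^*c)+m^2\|b\|_2^2=Q_0(b;c)-\frac{\tau(b^*c)^2}{\|b\|_2^2}.\]
The last claim now follows from the first.
\end{proof}

\subsection{Gaussian localization}
Fix $a\in L_1\cap L_\infty$ with $\|a\|_2=1$ and $\hat a$ compactly supported. Put
\[\sigma^2=\frac{\|\nabla a\|_2^2}{d},\qquad a_{t,\bw}=e^{\bw\cdot D-t|D|^2}a,\qquad\gamma_t(\bw)=(2\pi t)^{-\frac d2}e^{-\frac{|\bw|^2}{2t}} .\]

\begin{lemma}\label{flow}
For every $T>0$,
\[\Ent(a)\le\int\Ent(a_{T,\bw})\,\gamma_T(\bw)\,d\bw+\frac d2\log(1+4T\sigma^2).\]
\end{lemma}

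\begin{proof}
The map $(t,\bw)\mapsto a_{t,\bw}$ is smooth with values in $L_1\cap L_\infty$. For $0\le t\le T$, its derivatives and $\|a_{t,\bw}\|_2^{-1}$ grow at most exponentially in $|\bw|$. This justifies the integrations below.

Let $F$ be $K$ or $H_\delta$ with $\delta>0$. Let $F'$ and $F''$ be its real derivatives at $b=a_{t,\bw}$. Then
\[\partial_tF(a_{t,\bw})=-\sum_jF'[D_j^2b],\qquad\partial^2_{\bw_j}F(a_{t,\bw})=F'[D_j^2b]+F''[D_jb,D_jb].\]
Since $F(\al_\by b)$ does not depend on $\by$, we also have $F'[D_j^2b]=F''[iD_jb,iD_jb]$. Hence
\begin{align*}
\Big(\partial_t+\frac12\Delta_\bw\Big)F(a_{t,\bw})&=\frac12\sum_j\big(F''[D_jb,D_jb]-F''[iD_jb,iD_jb]\big)\\
&=2\re\sum_j\partial_z^2F(b+zD_jb).
\end{align*}
Integrate this against $\gamma_t(\bw)\,d\bw\,dt$. Subtract the identity for $K$ from the one for $H_\delta$, and let $\delta\to0$. By \eqref{reg} and Lemma \ref{hess},
\[\Ent(a)\le\int\Ent(a_{T,\bw})\gamma_T(\bw)\,d\bw+2\int_0^T\!\!\int\sum_j\|(D_j-m_j)a_{t,\bw}\|_2^2\,\gamma_t(\bw)\,d\bw\,dt ,\]
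where $m_j=m_j(t,\bw)$ is the number that minimizes $\|(D_j-m_j)a_{t,\bw}\|_2$.

We may therefore replace $m_j$ by $\ell\bw_j$, with $\ell=2\sigma^2/(1+4t\sigma^2)$. Note that
\[|\hat a_{t,\bw}(\bxi)|^2\gamma_t(\bw)=|\hat a(\bxi)|^2\gamma_t(\bw-2t\bxi).\]
So the inner integral is at most
\[(2\pi)^{-d}\iint|\bxi-\ell\bw|^2|\hat a(\bxi)|^2\gamma_t(\bw-2t\bxi)\,d\bw\,d\bxi=d\big((1-2t\ell)^2\sigma^2+\ell^2t\big)=\frac{d\,\sigma^2}{1+4t\sigma^2}.\]
Integration in $t$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lsi}]
\emph{Step 1.} Let $a$ be as in Lemma \ref{flow}. Define $G$ by $\hat G(\bxi)=(2/\pi)^{d/4}e^{-|\bxi|^2}$. Then $\|\hat G\|_2=1$, and $G^2/\|G\|_2^2$ is the standard Gaussian density. Substitute $\bw=2T\bfm$. Since $\Ent$ is homogeneous of degree two,
\[\int\Ent(a_{T,\bw})\gamma_T(\bw)\,d\bw=\int\Ent(b_{T,\bfm})\,d\bfm,\qquad\hat b_{T,\bfm}(\bxi)=T^{\frac d4}\hat G(\sqrt T(\bxi-\bfm))\,\hat a(\bxi).\]
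Define $c_{T,\bfm}\in\R_{\theta/T}$ by $\hat c_{T,\bfm}(\bxi)=\hat G(\bxi)\,\hat a(\bfm+\bxi/\sqrt T)$. By \eqref{inner} and \eqref{change},
\[\Ent(b_{T,\bfm})=\Ent(c_{T,\bfm})-\frac d2\|c_{T,\bfm}\|_2^2\log T,\qquad\int\|c_{T,\bfm}\|_2^2\,d\bfm=1 .\]
Lemma \ref{flow} now reads
\begin{equation}\label{afterflow}
\Ent(a)\le\int\Ent(c_{T,\bfm})\,d\bfm+\frac d2\log\Big(4\sigma^2+\frac1T\Big).
\end{equation}

\emph{Step 2.} Fix $q>2$ and put $A=\|G\|_q^2/\|G\|_2^2$. By Jensen's inequality and $\log u\le u-1$,
\[\Ent(c)\le\frac q{q-2}\|c\|_2^2\log\frac{\|c\|_q^2}{\|c\|_2^2}\le\frac q{q-2}\Big(\frac{\|c\|_q^2}{A}-\|c\|_2^2+\|c\|_2^2\log A\Big).\]
Since $\hat a$ is continuous, Lemma \ref{limit} shows that $\|c_{T,\bfm}\|_q\to|\hat a(\bfm)|\,\|G\|_q$ as $T\to\infty$. If $\hat a$ is supported in a ball of radius $L$ about $0$ and $T\ge1$, then $\hat c_{T,\bfm}$ vanishes on $\{|\bxi|<|\bfm|-L\}$. By \eqref{planch}, $\|c_{T,\bfm}\|_q$ then has Gaussian decay in $\bfm$, uniformly in $T$. Dominated convergence gives $\int\|c_{T,\bfm}\|_q^2\,d\bfm\to A$. Hence
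\[\limsup_{T\to\infty}\int\Ent(c_{T,\bfm})\,d\bfm\le\frac q{q-2}\log\frac{\|G\|_q^2}{\|G\|_2^2}.\]
As $q\downarrow2$, the right side tends to $\Ent(G)/\|G\|_2^2=-\frac d2\log(2\pi e)$. Together with \eqref{afterflow} this gives $\Ent(a)\le\frac d2\log\frac{2\sigma^2}{\pi e}$, as required.

\emph{Step 3.} For general $a$, choose $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi(0)=1$, and put $a_k=\chi(D/k)a$. Then $a_k\to a$ in $L_1$, the $a_k$ are bounded in $L_\infty$, and $\|\nabla a_k\|_2\le\|\nabla a\|_2$. The formula for the first derivative of $H_\delta$ shows that $H_\delta(a_k)\to H_\delta(a)$ for $\delta>0$. By \eqref{reg}, $\Ent(a_k)\to\Ent(a)$. So the inequality passes to the limit.
\end{proof}

\section{From entropy to Sobolev inequalities}

In this section we prove the general principle. Fix real numbers $d>0$ and $n\ge d$ with $n>2$, and put
\[\beta=n-\frac d2>1,\qquad q=\frac{2n}{n-2},\qquad p=\frac{2n-2}{n-2},\qquad\kappa=\frac{2p(n-d)}{d},\]
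\[S_{d,n}=\frac{\pi d(n-2)^2}{2(\beta-1)}\Big(\frac{\Gamma(\beta)}{\Gamma(n)}\Big)^{\frac2d}\Big(\frac{n-1}{\beta-1}\Big)^{\frac{2(n-d)}d}.\]
The Sobolev case is $n=d$. There $\kappa=0$ and $S_{d,d}=S_d$, and every factor with exponent $\kappa$ or $n-d$ is to be read as $1$. By maximizing over $\omega$, one sees that \eqref{LSI} is equivalent to
\begin{equation}\label{lin}
\cE(g)\ge\omega\Big(\Ent(g)+\frac d2\|g\|_2^2\log\frac{\pi e^2}{\omega}\Big)\qquad\text{for all }\omega>0 .
\end{equation}

\subsection{An inequality on the half-line}

\begin{prop}\label{oned}
Let $Z:(0,\infty)\to(0,\infty)$ be continuously differentiable. Assume that $N=\int_0^\infty Zt^{n-1}dt$ is finite and, if $n>d$, that $N'=\int_0^\infty Zt^{n-2}dt$ is finite. Let $E:(0,\infty)\to[0,\infty]$ be measurable, with
\begin{equation}\label{hyp}
E\ge\omega\Big(tZ'-Z\log Z+\frac d2Z\log\frac{\pi e^2}\omega\Big)\qquad\text{for all }t,\omega>0 .
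\end{equation}
Then
\[\int_0^\infty E(t)\,t^{n-3}dt\ge\frac{\pi d\,N\Lambda}{2(\beta-1)},\qquad\text{where}\quad\Lambda^{\frac d2}=\frac{\Gamma(\beta)}{N}\,\ell^{\,n-d},\quad\ell=\frac{N}{(\beta-1)N'} .\]
\end{prop}

\begin{proof}
Let $T$ be the increasing diffeomorphism of $(0,\infty)$ that carries the probability measure $d\mu=N^{-1}Zt^{n-1}dt$ to the Gamma law $\Gamma(\beta)^{-1}s^{\beta-1}e^{-s}ds$. With $u=tT'/T>0$, this means that
\begin{equation}\label{MA}
Z\,t^n=\frac N{\Gamma(\beta)}\,T^\beta e^{-T}u .
\end{equation}
In particular $\int T^{-1}d\mu=1/(\beta-1)$.

Apply \eqref{hyp} with $\omega=\pi\Lambda t^2/T(t)$. Multiply by $t^{n-3}$ and integrate over a compact interval $[t_0,t_1]\subset(0,\infty)$. For the term containing $Z'$ we integrate by parts:
\[\int_{t_0}^{t_1}\frac{t^nZ'}{T}\,dt=\Big[\frac{t^nZ}{T}\Big]_{t_0}^{t_1}+N\int_{t_0}^{t_1}\frac{u-n}{T}\,d\mu .\]
The boundary term at $t_1$ is positive, so
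\[\frac1{\pi\Lambda}\int_{t_0}^{t_1}E\,t^{n-3}dt\ge-\frac{t_0^nZ(t_0)}{T(t_0)}+N\int_{t_0}^{t_1}\frac JT\,d\mu,\qquad J=u-n-\log Z+\frac d2\log\frac{e^2T}{\Lambda t^2}.\]
Substitute for $\log Z$ from \eqref{MA} and use the definition of $\Lambda$. This gives
\[J=(u-\log u)+T+(n-d)\Big(\log\frac t{\ell T}-1\Big)\ge1+T-(n-d)\frac{\ell T}{t},\]
by two applications of $\log v\le v-1$.

The function $t^nZ/T$ is integrable with respect to $dt/t$. Hence it tends to $0$ along some sequence $t_0\to0$. Let $t_0\to0$ along this sequence and let $t_1\to\infty$. If $n>d$, then $\ell\int t^{-1}d\mu=1/(\beta-1)$. In all cases we obtain
\[\frac1{\pi\Lambda N}\int_0^\infty E\,t^{n-3}dt\ge\frac1{\beta-1}+1-\frac{n-d}{\beta-1}=\frac{d}{2(\beta-1)}.\qedhere\]
\end{proof}

\subsection{Gaussian decomposition}
For $t>0$ define
\[\phi_t(r)=\exp\Big(-\frac t2\,r^{-\frac2{n-2}}\Big)\quad(r>0),\qquad\phi_t(0)=0 .\]
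This function is smooth, bounded and Lipschitz, and it vanishes to infinite order at $0$. It maps the function $(1+|\by|^2)^{-(n-2)/2}$ to a Gaussian. For $r,\gamma>0$ we have
\begin{equation}\label{gamma}
\int_0^\infty\phi_t(r)^2\,t^{\gamma-1}dt=\Gamma(\gamma)\,r^{\frac{2\gamma}{n-2}},\qquad\int_0^\infty\phi_t'(r)^2\,t^{n-3}dt=c_n:=\frac{\Gamma(n)}{(n-2)^2}.
\end{equation}
We need the second identity in a form for finite differences, with a remainder.

\begin{lemma}\label{scalar}
For $r,s\ge0$,
\[\frac1{c_n}\int_0^\infty(\phi_t(r)-\phi_t(s))^2\,t^{n-3}dt\le(r-s)^2-\frac{(\sqrt r-\sqrt s)^4}{n-1}.\]
\end{lemma}

\begin{proof}
If $rs=0$, equality holds by \eqref{gamma}. Otherwise put $k=n-2$ and $r/s=e^{2u}$. Then
\[\int_0^\infty\phi_t(r)\phi_t(s)\,t^{k-1}dt=\Gamma(k)\,rs\,\cosh(2u/k)^{-k}.\]
Moreover $1-\cosh(2u/k)^{-k}\le k\log\cosh(2u/k)\le2u^2/k$. So the integral in the statement is at most $\Gamma(k)\big((r-s)^2+4rsu^2/k\big)$. On the other hand,
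\[(r-s)^2=16rs\big(\sinh^2(u/2)+\sinh^4(u/2)\big)\ge4rsu^2+(\sqrt r-\sqrt s)^4 .\]
It remains to note that $c_n=\Gamma(k)(k+1)/k$.
\end{proof}

\begin{prop}\label{key}
Let $a\in L_q(\M,\tau)$ be positive and nonzero, with $a\in L_p$ if $n>d$. Then $g_t=\phi_t(a)$ belongs to $L_1\cap L_\infty$. Let $E:(0,\infty)\to[0,\infty]$ be measurable, and suppose that for every $t$ inequality \eqref{lin} holds for $g_t$, with $E(t)$ in place of $\cE(g_t)$. Then
\[S_{d,n}\,\|a\|_q^{2+\kappa}\,\|a\|_p^{-\kappa}\le\frac1{c_n}\int_0^\infty E(t)\,t^{n-3}dt .\]
\end{prop}

\begin{proof}
The first claim holds because $\phi_t(r)\le\min(1,C_tr^q)$. The function $Z(t)=\tau(g_t^2)$ is a Laplace transform, finite for $t>0$, so it is smooth. We have $tZ'(t)=\tau(g_t^2\log g_t^2)$. Hence $\Ent(g_t)=tZ'-Z\log Z$, and \eqref{hyp} holds. By \eqref{gamma},
\[N=\Gamma(n)\|a\|_q^q,\qquad N'=\Gamma(n-1)\|a\|_p^p .\]
Insert these values in Proposition \ref{oned}, and use $q\big(1-\frac2d+\frac{2(n-d)}d\big)=2+\kappa$.
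\end{proof}

\subsection{Markov semigroups}
By a symmetric Markov semigroup on $(\M,\tau)$ we mean a semigroup of normal, positive, $\tau$-symmetric maps $P_h$ with $P_h1\le1$ that is strongly continuous on $L_2(\M)$. Its Dirichlet form is
\[\cE(b)=\lim_{h\downarrow0}\cE_h(b),\qquad\cE_h(b)=h^{-1}\tau\big(b^*(b-P_hb)\big).\]

\begin{theorem}\label{markov}
Suppose that \eqref{LSI} holds for all nonzero positive $g\in\dom\cE\cap L_1\cap L_\infty$. Let $a\in\dom\cE$ be positive, with $a\in L_p$ if $n>d$. Then
\[S_{d,n}\,\|a\|_q^{2+\kappa}\le\cE(a)\,\|a\|_p^\kappa .\]
\end{theorem}

\begin{proof}
First let $a=\sum_kr_ke_k$ be a finite sum, with $r_k>0$ and orthogonal projections $e_k$ of finite trace. Put $e=\sum_ke_k$. For real $\phi$ with $\phi(0)=0$,
\[h\,\cE_h(\phi(a))=\frac12\sum_{k,l}\tau(e_kP_he_l)\,(\phi(r_k)-\phi(r_l))^2+\sum_k\tau\big(e_k(1-P_he)\big)\,\phi(r_k)^2 .\]
All the coefficients are nonnegative. So Lemma \ref{scalar} gives
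\[\int_0^\infty\cE_h(\phi_t(a))\,t^{n-3}dt\le c_n\cE_h(a),\]
and we also see that $\cE_h(\min(a,L))\le\cE_h(a)$ for $L>0$. A general positive $a\in L_2$ is an $L_2$-limit of step functions of $a$, and $\cE_h$ is continuous on $L_2$. By Fatou's lemma, both inequalities extend to such $a$ and then pass to the limit $h\to0$.

If $a$ is bounded, then $a\in L_p\cap L_q$, and the theorem follows from Proposition \ref{key} with $E(t)=\cE(\phi_t(a))$. In general, apply this to $\min(a,L)$ and let $L\to\infty$.
\end{proof}

\subsection{Two commutative consequences}
The same argument allows a potential of either sign.

\begin{prop}\label{potential}
Let $M$ be a Riemannian manifold of dimension $d\ge3$, let $W$ be a continuous function on $M$, and let $\varrho>0$. Suppose that the form $\cE(f)=\varrho^{-1}\int(|\nabla f|^2+Wf^2)$ satisfies \eqref{lin} for all real $f\in C_c^\infty(M)$. Then, for such $f$,
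\[\varrho\,S_d\|f\|_{\frac{2d}{d-2}}^2\le\int|\nabla f|^2+\frac{d-2}{d-1}\,Wf^2 .\]
\end{prop}

\begin{proof}
Take $n=d$ and $f\neq0$. The functions $g_t=\phi_t(|f|)$ belong to $C_c^\infty(M)$, and $E(t)=\cE(g_t)$ is positive by \eqref{lin}. By \eqref{gamma},
\[\int_0^\infty|\nabla g_t|^2t^{d-3}dt\le c_d|\nabla f|^2,\qquad\int_0^\infty g_t^2\,t^{d-3}dt=c_d\,\frac{d-2}{d-1}\,f^2 .\]
Now apply Proposition \ref{key}.
\end{proof}

Brendle \cite{Br2} proved that on a closed $d$-dimensional submanifold of a Euclidean space, with mean curvature vector $H$, every smooth $\rho>0$ satisfies
\begin{equation}\label{brendle}
\int\rho\Big(\log\rho+d+\frac d2\log4\pi\Big)-\int\frac{|\nabla\rho|^2}\rho-\int\rho|H|^2\le\Big(\int\rho\Big)\log\int\rho .
\end{equation}

\begin{cor}\label{sub}
Let $M$ be a submanifold of dimension $d\ge3$ of a Euclidean space, of any codimension. For real $f\in C_c^\infty(M)$,
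\[S_d\|f\|_{\frac{2d}{d-2}}^2\le\int_M|\nabla f|^2+\frac{d-2}{4(d-1)}|H|^2f^2 .\]
\end{cor}

\begin{proof}
We may assume that $M$ is closed. Indeed, take a compact domain with smooth boundary whose interior contains the support of $f$. By Whitney's theorem, its double embeds in a larger Euclidean space by a map that agrees with the inclusion near the support of $f$.

For smooth real $g$, put $\rho=g^2+\epsilon$ in \eqref{brendle} and let $\epsilon\to0$. This gives \eqref{lin} with $W=|H|^2/4$, $\varrho=1$ and $\omega=1/4$. Dilating $M$ gives all $\omega>0$. So Proposition \ref{potential} applies.
\end{proof}

For minimal $M$ the constant $S_d$ cannot be improved, as one sees by concentrating $f$ at a point.

Now let $(M,g)$ be closed, of dimension $d\ge3$, with scalar curvature $R$. Perelman's entropy \cite{Pe} and the Yamabe constant are
\begin{align*}
\nu(g)&=\inf_{s>0,\ \|f\|_2=1}\Big\{s\int(4|\nabla f|^2+Rf^2)-\Ent(f)-\frac d2\log(4\pi s)-d\Big\},\\
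Y(M,[g])&=\inf_{\|f\|_{2d/(d-2)}=1}\int\frac{4(d-1)}{d-2}|\nabla f|^2+Rf^2 .
\end{align*}
For the round sphere, $Y(\mathbb S^d)=\frac{4(d-1)}{d-2}S_d$.

\begin{cor}\label{yamabe}
If $\nu(g)>-\infty$, then $Y(M,[g])\ge e^{2\nu(g)/d}\,Y(\mathbb S^d)$.
\end{cor}

\begin{proof}
Put $W=R/4$ and $\varrho=e^{2\nu(g)/d}$. The definition of $\nu(g)$, with $4s=(\varrho\omega)^{-1}$, gives the hypothesis of Proposition \ref{potential}.
\end{proof}

This proves Theorem \ref{D}, where in part ii) it is understood that $\nu(g)$ is finite.

\section{Sharp inequalities on \texorpdfstring{$\R_\theta$}{quantum Euclidean spaces}}

In this section we return to $\R_\theta$. The dimension $d\ge2$ is now an integer, and $n,p,q,\kappa$ are as in Section 4.

\subsection{The best constant}

\begin{theorem}\label{main}
Let $a\in L_q(\R_\theta)$, with $a\in L_p(\R_\theta)$ if $n>d$. Then
\begin{equation}\label{GN}
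S_{d,n}\,\|a\|_q^{2+\kappa}\le\|\nabla a\|_2^2\,\|a\|_p^\kappa .
\end{equation}
The constant $S_{d,n}$ is optimal, already on $\cS_\theta$. If $\theta\neq0$ and $a\ne0$, the inequality is strict.
\end{theorem}

\begin{proof}
We may assume that $a\neq0$ and $\|\nabla a\|_2<\infty$.

\emph{Step 1. The inequality.} By \eqref{quot} and \eqref{AYi},
\[\big\|\nabla|a|\big\|_2^2+\big\|\nabla|a^*|\big\|_2^2\le2\|\nabla a\|_2^2 .\]
The operators $a$, $|a|$ and $|a^*|$ have the same $L_p$ and $L_q$ norms. So both for \eqref{GN} and for its strictness we may assume that $a\ge0$.

Fix an orthonormal basis $(\be_j)$ and put $g_t=\phi_t(a)$. Let $\nu_{j,h}$ be the measure of Lemma \ref{joint} for the pair $\al_{h\be_j}(a)$, $a$, and set
\[\mathcal R_j(h)=h^{-2}\int(\sqrt r-\sqrt s)^4\,d\nu_{j,h}(r,s).\]
Integrating Lemma \ref{scalar} against $h^{-2}\nu_{j,h}$ gives
\[\frac1{c_n}\int_0^\infty\frac{\|\al_{h\be_j}(g_t)-g_t\|_2^2}{h^2}\,t^{n-3}dt+\frac{\mathcal R_j(h)}{n-1}\le\frac{\|\al_{h\be_j}(a)-a\|_2^2}{h^2}.\]
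Let $h\to0$ along a sequence that realizes $\limsup\mathcal R_j(h)$, and use \eqref{quot} and Fatou's lemma. Then sum over $j$. By Theorem \ref{lsi}, Proposition \ref{key} applies with $E(t)=\|\nabla g_t\|_2^2$. We obtain
\begin{equation}\label{remainder}
S_{d,n}\|a\|_q^{2+\kappa}\|a\|_p^{-\kappa}+\frac1{n-1}\sum_j\limsup_{h\to0}\mathcal R_j(h)\le\|\nabla a\|_2^2 .
\end{equation}
In particular \eqref{GN} holds.

\emph{Step 2. Optimality.} Suppose that \eqref{GN} holds on $\cS_\theta$ with a constant $S$. The two sides scale in the same way under dilations. By \eqref{change}, the inequality holds with the constant $S$ on $\cS_{\epsilon\theta}$ for every $\epsilon>0$. By Lemma \ref{limit}, it holds for all Schwartz functions on $\R^d$. By a cutoff argument, it holds for $f(\by)=(1+|\by|^2)^{-(n-2)/2}$. For this function
\[\|f\|_q^q=\pi^{\frac d2}\frac{\Gamma(\beta)}{\Gamma(n)},\qquad\|f\|_p^p=\frac{n-1}{\beta-1}\|f\|_q^q,\qquad\|\nabla f\|_2^2=\frac{d(n-2)^2}{2(\beta-1)}\|f\|_q^q .\]
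These values give equality in \eqref{GN}. Hence $S\le S_{d,n}$.

\emph{Step 3. Strictness.} Let $\theta\ne0$, and suppose that $a\ge0$ gives equality. Choose the basis so that $\be=\be_1$ lies in the range of $\theta$. By \eqref{inner}, there is a strongly continuous unitary group $u_h\in\R_\theta$ with $\al_{h\be}(\,\cdot\,)=u_h(\,\cdot\,)u_h^*$. By \eqref{remainder}, $\mathcal R_1(h)\to0$.

Let $\phi(r)=\min((r-\epsilon)_+,1)$, with $\epsilon>0$ so small that $b=\phi(a)\neq0$. Then $b\in L_2\cap L_\infty$. Put $b_h=u_hbu_h^*$ and $z_h=(b_h-b)/h$. Since $\phi$ is Lipschitz, Lemma \ref{joint} and \eqref{quot} show that $z_h$ converges in $L_2$ to the self-adjoint operator $z=iD_\be b$. Expanding the square and using the trace property, we find
\[\|b_hz_h-z_hb\|_2^2=h^{-2}\|b_h^2-2b_hb+b^2\|_2^2=h^{-2}\int(\phi(r)-\phi(s))^4\,d\nu_{1,h}.\]
Since $|\phi(r)-\phi(s)|\le C|\sqrt r-\sqrt s|$, the right side is at most $C^4\mathcal R_1(h)$, which tends to $0$. Also $b_h\to b$ strongly and boundedly. Hence $bz=zb$.

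It follows that $\tau_\theta(z[u_h,b])=0$. Therefore
\[h\,\tau_\theta(zz_h)=\tau_\theta\big(z[u_h,b]u_h^*\big)=\tau_\theta\big((u_h^*-1)z\,[u_h,b]\big).\]
As $\|[u_h,b]\|_2=|h|\,\|z_h\|_2$, we get $|\tau_\theta(zz_h)|\le\|(u_h^*-1)z\|_2\|z_h\|_2\to0$. Thus $z=0$, which means that $(\be\cdot\bxi)\,\hat b(\bxi)=0$ almost everywhere. So $b=0$, a contradiction.
\end{proof}

\begin{rem}
By duality, the case $n=d$ gives the sharp Hardy--Littlewood--Sobolev inequality for the Newtonian potential on $\R_\theta$:
\[S_d\,\big\||D|^{-1}b\big\|_2^2\le\|b\|^2_{\frac{2d}{d+2}} .\]
We do not determine the best constants for the other powers of $|D|$, or for gradients in $L_p$ with $p\ne2$.
\end{rem}

\subsection{Noncommutative derivatives}
For a real $d\times d$ matrix $B$, consider the connection on $\cS_\theta$ given by
\[\xi_j\psi=D_j\psi+\psi\sum_kB_{jk}x_k .\]
Let $x_k$ act by left multiplication. A direct calculation gives
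\[[\xi_j,x_k]=-i\delta_{jk},\qquad[\xi_j,\xi_k]=-i\theta'_{jk},\qquad\theta'=B^t-B-B\theta B^t .\]
Since $I+\theta\theta'=(I-\theta B)(I+\theta B^t)$, and the two factors have the same determinant,
\begin{equation}\label{det}
\det\Theta=\det(I+\theta\theta')=\det(I+\theta B^t)^2 .
\end{equation}

Every curvature $\theta'$ arises in this way. Indeed, the radical of the form $\Theta$ meets the span of the $x_k$ trivially. By Witt's theorem, the quotient by the radical embeds in the symplectic space spanned by the $x_k$ and $D_j$, by a map that fixes each $x_k$. The image of $\xi_j$ differs from $D_j$ by an element commuting with all the $x_k$. Such an element is a linear combination of the right multiplications by $x_1,\dots,x_d$.

\begin{theorem}\label{curved}
Let $d\ge3$, and put $S_\Theta=\frac12\big(1+(\det\Theta)^{1/d}\big)S_d$. Then
\[S_\Theta\|\psi\|_{\frac{2d}{d-2}}^2\le\sum_j\|\xi_j\psi\|_2^2\qquad(\psi\in\cS_\theta).\]
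The constant is optimal if $B=0$ or $\theta=0$. Moreover, $\sum_j\xi_j^2-V\ge0$ as a form on $\cS_\theta$ for every self-adjoint $V\in L_{d/2}(\R_\theta)$ with $\|V\|_{d/2}\le S_\Theta$.
\end{theorem}

\begin{proof}
Put $q=2d/(d-2)$, $C=I+\theta B^t$ and $U_\by\psi=\al_\by(\psi)\la_\theta(B^t\by)$. For the standard basis $(\be_j)$, we have $h^{-1}(U_{h\be_j}\psi-\psi)\to i\xi_j\psi$ in $L_2$. By \eqref{inner},
\[|(U_\by\psi)^*|=\al_\by(|\psi^*|),\qquad|U_\by\psi|=\al_{C\by}(|\psi|).\]
So \eqref{AYi} and \eqref{quot} give
\[\big\|\nabla|\psi^*|\big\|_2^2+\sum_j\big\|D_{C\be_j}|\psi|\big\|_2^2\le2\sum_j\|\xi_j\psi\|_2^2 .\]
By Theorem \ref{main}, the first term is at least $S_d\|\psi\|_q^2$. If $C$ is invertible, transfer $|\psi|$ to $\R_{\tilde\theta}$ by \eqref{change}. Theorem \ref{main} holds there with the same constant, so the second term is at least
\[|\det C|^{1-\frac2q}S_d\|\psi\|_q^2=|\det C|^{\frac2d}S_d\|\psi\|_q^2 .\]
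This bound is trivial if $C$ is singular. The inequality now follows from \eqref{det}.

For $B=0$, optimality is part of Theorem \ref{main}. For $\theta=0$, it follows by concentrating $\psi$ at the origin. The last claim follows from H\"older's inequality, which gives $|\tau_\theta(\psi^*V\psi)|\le\|V\|_{d/2}\|\psi\|_q^2$.
\end{proof}

\subsection{A concrete example for \texorpdfstring{$d=6$}{d=6}}
We do not claim that $S_\Theta$ is optimal for every curvature. The following example shows, however, that it cannot be replaced by $S_d$.

Let $d=2m\ge4$, let $\theta$ be the standard symplectic matrix, and take $B=\theta^{-1}$. Then $\det\Theta=0$. Since $D_j\psi=[(\theta^{-1}x)_j,\psi]$, the operator $\xi_j$ is left multiplication by $(\theta^{-1}x)_j$. Here $\R_\theta\cong B(L_2(\R^m))$ with $\tau_\theta=(2\pi)^m\mathrm{Tr}$, and $|x|^2$ is the harmonic oscillator, whose lowest eigenvalue is $m$. Schatten norms decrease with the exponent, so
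\[\sum_j\|\xi_j\psi\|_2^2=\tau_\theta(\psi^*|x|^2\psi)\ge m\|\psi\|_2^2\ge2\pi m\,\|\psi\|_{\frac{2d}{d-2}}^2 .\]
Equality holds throughout when $\psi$ is the projection onto the ground state. Thus the best constant for this connection is $\pi d$, and it is attained. For $d=6$ it equals $6\pi$, whereas $S_6=24\pi\cdot60^{-1/3}>6\pi$. So on $\R_\theta$ a connection of constant curvature can have a smaller Sobolev constant than the flat one.

\end{document}
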